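# 1-COHOMOLOGY GROUPS FOR ACTIONS OF ARBITRARY NON-AMENABLE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every countable non-amenable group $G$ we construct free, weakly mixing, strongly ergodic measure preserving actions $\sigma^S$, $S\subset\mathbb N$, such that the Polish group $\mathrm H^1(\sigma^S)$ embeds into $\mathrm H^1(\sigma^{S'})$ if and only if $S\subset S'$. Hence the 1-cohomology group takes continuum many values on the free ergodic actions of $G$. Popa obtained this conclusion for groups with an infinite wq-normal subgroup having the relative property (T), and it fails for all amenable groups. We also determine exactly when his formula $\mathrm H^1(\sigma_\Lambda)=\mathrm{Char}(G)\times\Lambda$ holds on torsion subgroups.

## 0. Introduction

Let $\sigma$ be a measure preserving (m.p.) action of a countable group $G$ on a standard probability space $(X,\mu)$, and write $\sigma_g(f)(x)=f(g^{-1}x)$ for $f\in A=L^\infty(X,\mu)$. The maps $w:G\to\mathcal U(A)$ with $w_{gh}=w_g\sigma_g(w_h)$ form an abelian Polish group $\mathrm Z^1(\sigma)$ for pointwise $\|\cdot\|_2$-convergence. It contains the group $\mathrm B^1(\sigma)$ of coboundaries $(\partial u)_g=\sigma_g(u)u^*$, $u\in\mathcal U(A)$. We always give $\mathrm H^1(\sigma)=\mathrm Z^1(\sigma)/\mathrm B^1(\sigma)$ the quotient topology. For free ergodic actions, this topological group is an invariant of stable orbit equivalence ([P06], 1.5.2).

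Denote by $\beta$ the Bernoulli shift of $G$ on $\mathbb T^G$. In [P06], Popa associated with each countable abelian group $\Lambda$ a free quotient $\sigma_\Lambda$ of $\beta$. For $G$ in the class $w\mathcal T$ of groups having an infinite wq-normal subgroup with the relative property (T), he proved that
$$\mathrm H^1(\sigma_\Lambda)\simeq\mathrm{Char}(G)\times\Lambda. \tag{0.1}$$
Such a group therefore has continuum many actions with distinct $\mathrm H^1$-groups. He reached the same conclusion for certain free products with a factor in $w\mathcal T$. His proof of (0.1) works whenever $\mathrm H^1(\beta)=\mathrm{Char}(G)$, so it also applies to the groups in the later cocycle superrigidity theorems of [P08], [PS12], [BT18].

Some hypothesis is necessary for (0.1). For any action of the free group $\mathbb F_n$, the group $\mathrm H^1$ is a quotient of $\mathcal U(A)^n$, and is thus connected. Indeed, Popa suggested that $\mathrm H^1$ might be less useful for free groups ([P06], Remarks 3.8). The existence of continuum many orbit inequivalent actions of each non-amenable group was later established by other means ([GP05], [I11], [E07]), using the relative property (T) of $\mathbb Z^2\subset\mathbb Z^2\rtimes\mathbb F_2$ and the Gaboriau–Lyons theorem [GL09]. Cohomology reappears in [T07] and [GaLu17], through variants of $\mathrm H^1$ that involve distinguished subgroups and serve as conjugacy invariants.

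We show here that $\mathrm H^1$ itself distinguishes a continuum of actions, with no rigidity assumption on $G$. We write $\mathbb N=\{1,2,\dots\}$.

**Theorem 1.** *Every countable non-amenable group $G$ has a family $(\sigma^S)_{S\subset\mathbb N}$ of free m.p. actions with stable spectral gap (so weakly mixing and strongly ergodic) with the following property. The Polish group $\mathrm H^1(\sigma^S)$ is isomorphic to a closed subgroup of $\mathrm H^1(\sigma^{S'})$ if and only if $S\subset S'$. In particular, these groups are mutually non-isomorphic, and the actions are mutually non stably orbit equivalent.*

All free ergodic actions of an infinite amenable group are orbit equivalent [OW80]. So the class of groups in Theorem 1 is the largest possible:

**Corollary 2.** *Let $G$ be a countably infinite group. Up to isomorphism, the number of topological groups $\mathrm H^1(\sigma)$, for $\sigma$ a free ergodic m.p. action of $G$, is $1$ if $G$ is amenable and $2^{\aleph_0}$ otherwise.*

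The construction of the actions depends on the following alternative.

**Theorem 3.** *Let $G$ be a countable non-amenable group.*

*$1^\circ$. Suppose $\mathrm H^1(\beta)/\mathrm{Char}(G)$ is torsion free. Then for every countable abelian group $\Lambda$, the two sides of (0.1) have topologically isomorphic torsion subgroups.*

*$2^\circ$. Otherwise, the conclusion of $1^\circ$ fails for every $\Lambda$. In this case $\beta$ has extensions $\rho_I$, $I\subset\mathbb N$, by compact abelian groups, all with stable spectral gap, which satisfy the following. If $\sigma'$ is any strongly ergodic m.p. action of any countable group, then a continuous injective morphism $\mathrm H^1(\rho_I)\to\mathrm H^1(\sigma')$ exists for at most countably many $I$.*

Part $1^\circ$ follows from Popa's argument, and the work lies in part $2^\circ$. There, the role of property (T) is taken by a rigidity property shared by the $\mathrm H^1$-groups of all strongly ergodic actions. Call a finite non-empty family $(a_i)_{i\in J}$ in a finite abelian group $V$ *balanced* if
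$$\frac1{|J|}\sum_{i\in J}\operatorname{Re}\gamma(a_i)\le\frac12\qquad\text{for every character }\gamma\ne1\text{ of }V.$$

**Theorem 4.** *Let $p$ be a prime, $V$ a vector space over $\mathbb Z/p$ with basis $e_1,e_2,\dots$, and $V_k$ the span of $e_1,\dots,e_k$. Let $J=\bigsqcup_{k\ge k_0}J_k$, and suppose that $(a_i)_{i\in J_k}$ is a balanced family in $V_k$ for each $k\geq k_0$. If $\sigma$ is a strongly ergodic m.p. action of a countable group, then there are at most countably many group morphisms $\theta:V\to\mathrm H^1(\sigma)$ with $\lim_{i\to\infty}\theta(a_i)=1$.*

Several ideas in the proofs come from elsewhere. Deducing countability from local rigidity and separability goes back to Connes [C80], and our use of it is modelled on [O04] and [H05]. Ioana [I16] used spectral gap in place of property (T) to obtain local rigidity for profinite actions. Lemma 2.1 is a form of the Blum–Luby–Rubinfeld linearity test ([BLR93]; compare [DOT19]). Balanced families are small-bias sets [NN93], and the idea of dividing a Hamming space by a code with large distance and large dual distance is from Khot and Naor [KN06]. The small cocycles in Section 4 come from a resampling version of Popa's malleability. We use neither the relative property (T) nor [GL09], so we also obtain a different proof of Epstein's theorem [E07].

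Section 1 collects standard facts, and Section 2 contains the proof of Theorem 4. Sections 3 and 4 treat the two cases of Theorem 3 and prove Theorem 1 in each.

## 1. 1-cohomology for strongly ergodic actions

*1.1. Lengths.* We write $\tau$ for the integral. Fix a symmetric probability measure $m$ on $G$ with $m(g)>0$ for all $g$. Regarding a cocycle as a function on $(G\times X,m\times\mu)$, put
$$|w|=\|w-1\|_{L^2(m\times\mu)},\qquad \|c\|=\inf\{|w| : [w]=c\}\quad(c\in\mathrm H^1(\sigma)).$$
These lengths are symmetric and subadditive, and they define the topologies of $\mathrm Z^1(\sigma)$ and $\mathrm H^1(\sigma)$. For $f\in L^2(X)$ let
$$e(f)^2=\sum_gm(g)\|\sigma_g(f)-f\|_2^2.$$
Thus $e(u)=|\partial u|$ when $u$ is unitary.

The action is *strongly ergodic* if it has no non-trivial asymptotically invariant sequence of sets. By passing to level sets, this is equivalent to the following condition.

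**(1.1.1)** For each $\eta>0$ there is $\delta>0$ such that $\|f\|_\infty\le2$ and $e(f)\le\delta$ imply $\|f-\tau(f)\|_2\le\eta$.

In that case, a unitary $u$ with $|\partial u|$ small is close in $\|\cdot\|_2$ to a scalar in $\mathbb T$. So if $\partial u_n$ converges, then $u_n$ is Cauchy in $\mathcal U(A)/\mathbb T$. Hence $\mathrm B^1(\sigma)$ is closed, $\mathrm H^1(\sigma)$ is Polish, and $\|c\|=0$ only for $c=1$ (cf. [P06], 1.6).

*1.2. Liftings.* The group $\mathrm B^1(\sigma)$ is divisible, because $\mathcal U(A)$ is. It is therefore an algebraic direct summand of $\mathrm Z^1(\sigma)$. Consequently each morphism $\theta:V\to\mathrm H^1(\sigma)$ has a *lifting*, that is, a morphism $v\mapsto w^v\in\mathrm Z^1(\sigma)$ with $[w^v]=\theta(v)$. When $V$ is finite abelian, we view a lifting as a map $(g,x)\mapsto w_g(x)\in\widehat V$. Its *support* is the set of $(g,x)$ where this character is non-trivial.

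*1.3. Stable spectral gap.* For a unitary representation $\pi$ of $G$, let $\pi(m)=\sum_gm(g)\pi(g)$ and
$$r(\pi)=\sup_{\pi'}\|(\pi\otimes\pi')(m)\|,$$
where $\pi'$ runs over all unitary representations. Then $r(\pi\otimes\pi')\le r(\pi)$ and $r(\bigoplus_n\pi_n)=\sup_nr(\pi_n)$.

Let $\kappa_\sigma$ be the representation on $L^2(X)\ominus\mathbb C$. The action has *stable spectral gap* if $r(\kappa_\sigma)<1$. Such an action is strongly ergodic and weakly mixing. A bound $r(\kappa_\sigma)\le r_0$ passes to quotients, and to countable diagonal products of actions satisfying it.

The representation $\kappa_\beta$ is contained in a multiple of the regular representation $\lambda_G$, since non-empty finite subsets of $G$ have finite stabilizers. If $G$ is non-amenable, Fell's absorption principle and Kesten's theorem give
$$r(\kappa_\beta)\le\|\lambda_G(m)\|<1.$$
Note also that every Bernoulli shift of $G$ with non-atomic standard base is isomorphic to $\beta$.

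A cocycle $w$ defines a representation $\pi_w(g)\xi=w_g\sigma_g(\xi)$ on $L^2(X)$, and
$$|w\,\partial u|^2=2-2\langle\pi_w(m)u,u\rangle\qquad(u\in\mathcal U(A)).\tag{1.3.1}$$

**1.4. Lemma.** *Let $\sigma,\sigma'$ be actions of $G$ with stable spectral gap, and let $w\in\mathrm Z^1(\sigma)$.*

*$1^\circ$. If $w$ is not a coboundary, then $\|\pi_w(m)\|<1$.*

*$2^\circ$. The natural map $\mathrm H^1(\sigma)\to\mathrm H^1(\sigma\times\sigma')$ is a topological isomorphism onto a closed subgroup.*

*$3^\circ$. If $w\otimes w^*$ is a coboundary for $\sigma\times\sigma$, then $w$ is cohomologous to a character.*

*Proof.* $1^\circ$. Suppose the norm is $1$. Since $m$ has full support, $\pi_w$ has almost invariant unit vectors $\xi_n$. Their absolute values are almost invariant under $\sigma$, so they tend to $1$ in $L^2$. Write $\xi_n=u_n|\xi_n|$ with $u_n$ unitary. Then $\|u_n-\xi_n\|_2\to0$, so $w\,\partial u_n\to1$. As $\mathrm B^1(\sigma)$ is closed, it contains $w$.

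$2^\circ$. Let $U$ be a unitary on $X\times X'$ and put $\varepsilon=|(w\otimes1)\partial U|$. Write $U=U_0+U_1$ according to the decomposition $\pi_{w\otimes1}=\pi_w\oplus(\pi_w\otimes\kappa_{\sigma'})$. By (1.3.1),
$$\varepsilon^2\ge2(1-r(\kappa_{\sigma'}))\|U_1\|_2^2.$$
Write $U_0=u|U_0|$ with $u\in\mathcal U(A)$. Then $\|U-u\|_2\le2\|U_1\|_2$, and hence
$$|w\,\partial u|\le\varepsilon+4\|U_1\|_2\le C\varepsilon,$$
where $C$ depends only on $\sigma'$ and $m$. So the map is bi-Lipschitz onto its image. The image is complete, and therefore closed.

$3^\circ$. The representation $\pi_w\otimes\overline{\pi_w}$ has a non-zero invariant vector. So $\pi_w$ has a non-zero finite dimensional invariant subspace $\mathcal H$. If $(\xi_j)$ is an orthonormal basis of $\mathcal H$, then $\sum_j|\xi_j|^2$ is invariant, hence constant. The functions $\xi\overline{\xi'}$, for $\xi,\xi'\in\mathcal H$, thus span a finite dimensional $\sigma$-invariant subspace of $A$. By weak mixing they are constant. It follows that $\mathcal H=\mathbb Cu$ for a unitary $u$, and then $w\,\partial u$ is scalar valued. Q.E.D.

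## 2. Morphisms into 1-cohomology groups

Throughout this section $\sigma$ is a strongly ergodic action. It is essential that none of the constants below depend on the finite group $V$.

If $\gamma$ is a random character of a finite abelian group $V$, then
$$\mathbb P(\gamma\ne1)\le\tfrac12\max_{v\in V}\mathbb E|\gamma(v)-1|^2.\tag{2.0}$$
Indeed, the average of $|\gamma(v)-1|^2$ over $v$ equals $2$ whenever $\gamma\neq1$.

**2.1. Lemma.** *Let $V$ be a finite abelian group and $\Omega$ a probability space. Suppose $\phi:V\to\mathcal U(L^\infty(\Omega))$ satisfies $\|\phi_{v+v'}-\phi_v\phi_{v'}\|_2\le s$ for all $v,v'$. Then there is a morphism $\psi:V\to\mathcal U(L^\infty(\Omega))$ with $\|\psi_v-\phi_v\|_2\le4s$ for all $v$.*

*Proof.* For $\omega\in\Omega$ and $\gamma\in\widehat V$, let $P_\omega(\gamma)$ be the squared modulus of the Fourier coefficient of $v\mapsto\phi_v(\omega)$ at $\gamma$. By Parseval's identity, $P_\omega$ is a probability measure and
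$$\sum_\gamma P_\omega(\gamma)\gamma(v)=\frac1{|V|}\sum_{v'}\phi_{v+v'}(\omega)\overline{\phi_{v'}(\omega)}.$$
Choose $\omega$ at random, and then choose $\gamma,\gamma'$ independently with law $P_\omega$. The formula above gives
$$\mathbb E|\gamma(v)-\phi_v(\omega)|^2=\frac1{|V|}\sum_{v'}\|\phi_{v+v'}-\phi_v\phi_{v'}\|_2^2\le s^2.$$
Hence $\mathbb E|\gamma(v)-\gamma'(v)|^2\le4s^2$, and $\mathbb P(\gamma\ne\gamma')\le2s^2$ by (2.0).

Let $\psi(\omega)$ be a measurably chosen character of largest $P_\omega$-mass. This mass is at least $\sum_\gamma P_\omega(\gamma)^2$, so $\mathbb P(\gamma\ne\psi(\omega))\le2s^2$. With $\psi_v(\omega)=\psi(\omega)(v)$, we obtain $\|\psi_v-\phi_v\|_2\le2\sqrt2\,s+s\le4s$. Q.E.D.

**2.2. Lemma.** *For each $\eta>0$ there is $\delta>0$ with the following property. If $V$ is finite abelian and $\theta:V\to\mathrm H^1(\sigma)$ is a morphism with $\|\theta(v)\|<\delta$ for all $v$, then $\theta$ has a lifting whose support has measure at most $\eta$.*

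*Proof.* Fix $s>0$ with $(9s)^2/2\le\eta$. By (1.1.1) there is $0<\delta\le s$ such that $\|z\otimes z^*-1\|_2\le s$ for every $z\in\mathcal U(A)$ with $|\partial z|\le3\delta$.

Take any lifting $(w^v)$, and unitaries $u_v$ with $|w^v\partial u_v|<\delta$. Since $w^{v+v'}=w^vw^{v'}$, we have
$$|\partial(u_{v+v'}u_v^*u_{v'}^*)|\le3\delta.$$
So Lemma 2.1 applies to $\phi_v=u_v\otimes u_v^*$ on $X\times X$. Let $\psi$ be the resulting morphism and put
$$C^v_g(x,y)=w^v_g(x)\,\psi_v(g^{-1}x,y)\,\overline{\psi_v(x,y)}.$$
For almost every $y$, the map $v\mapsto C^v(\cdot,y)$ is a lifting of $\theta$.

If we replace $\psi$ by $\phi$ in this formula, we get $(w^v\partial u_v)_g(x)$. Therefore
$$\|C^v-1\|_{L^2(m\times\mu\times\mu)}\le\delta+8s\le9s.$$
By (2.0), the character $v\mapsto C^v_g(x,y)$ is non-trivial on a set of triples $(g,x,y)$ of measure at most $\eta$. By Fubini's theorem, some $y$ gives the required lifting. Q.E.D.

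The next statement shows that a morphism which is small on a balanced family is either small everywhere or has a definite size.

**2.3. Proposition.** *There is $\delta>0$ such that for every $\eta>0$ one can find $\varepsilon>0$ with the following property. Let $(a_i)_{i\in J}$ be a balanced family in a finite abelian group $V$. If a morphism $\theta:V\to\mathrm H^1(\sigma)$ satisfies*
$$\max_{v\in V}\|\theta(v)\|<\delta\qquad\text{and}\qquad\max_{i\in J}\|\theta(a_i)\|<\varepsilon,$$
*then $\max_{v\in V}\|\theta(v)\|<\eta$.*

*Proof.* Choose $s>0$ such that every unitary $u$ with $|\partial u|\le3s$ is within $1/6$ of $\mathbb T$ in $\|\cdot\|_2$. Let $\delta$ be the constant given by Lemma 2.2 for supports of measure $s^2$.

Let $\varepsilon\le s$ and let $\theta$ be as in the statement. Take a lifting $w$ whose support has measure at most $s^2$, so that $|w^v|\le2s$ for all $v$. Choose unitaries $u_i$ with $|w^{a_i}\partial u_i|<\varepsilon$. Then $|\partial u_i|\le3s$. After multiplying by scalars, we may assume that $\|u_i-1\|_2\le1/6$.

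Give $\mathbb C^J$ the norm $\|z\|^2=|J|^{-1}\sum_i|z_i|^2$. The group $\widehat V$ acts on it isometrically by $\gamma\cdot z=(\gamma(a_i)z_i)_i$. Let $\mathbf 1=(1,\dots,1)$. Because the family is balanced,
$$\|\gamma\cdot\mathbf 1-\gamma'\cdot\mathbf 1\|\ge1\qquad(\gamma\ne\gamma').\tag{2.3.1}$$
Define
$$f(x)=(u_i(x))_i,\qquad h(x)=\operatorname{dist}(f(x),\widehat V\cdot\mathbf 1),\qquad d(g,x)=\|w_g(x)\cdot f(g^{-1}x)-f(x)\|.$$
By the choice of the $u_i$, we have $\|d\|_2\le\varepsilon$, $0\le h\le2$ and $\tau(h)\le1/6$.

The distance to $\widehat V\cdot\mathbf 1$ is $\widehat V$-invariant, so $|h(g^{-1}x)-h(x)|\le d(g,x)$. Thus $e(h)\le\varepsilon$. By (1.1.1) we get $\|h-\tau(h)\|_2\le\zeta(\varepsilon)$, where $\zeta$ depends only on $\sigma$ and $m$, and $\zeta(\varepsilon)\to0$ as $\varepsilon\to0$. Chebyshev's inequality gives
$$\mu\{h\ge1/3\}\le36\,\zeta(\varepsilon)^2.$$

Choose $\gamma(x)\in\widehat V$ measurably with $\|f(x)-\gamma(x)\cdot\mathbf 1\|=h(x)$. If $h(x)$, $h(g^{-1}x)$ and $d(g,x)$ are all less than $1/3$, then (2.3.1) forces
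$$w_g(x)\gamma(g^{-1}x)=\gamma(x).$$
Put $\gamma_v(x)=\gamma(x)(v)$. We have shown that each cocycle $w^v\partial\gamma_v$ equals $1$ outside a set of measure at most $72\zeta(\varepsilon)^2+9\varepsilon^2$. Hence
$$\|\theta(v)\|^2\le4\big(72\zeta(\varepsilon)^2+9\varepsilon^2\big),$$
which is less than $\eta^2$ when $\varepsilon$ is small enough. Q.E.D.

*2.4. Proof of Theorem 4.* Denote by $\mathcal L$ the group of morphisms in the statement. Let $\delta$ be as in 2.3, and let $\varepsilon$ correspond to $\eta=\delta/2$. We may assume that $p\varepsilon\le\delta/2$.

We claim that $\theta\in\mathcal L$ is trivial if, for some $n\ge k_0$,
$$\max_{v\in V_n}\|\theta(v)\|<\delta/2\qquad\text{and}\qquad\|\theta(a_i)\|<\varepsilon\quad(i\in J_k,\ k>n).$$

Suppose that $\|\theta(v)\|<\delta/2$ on $V_k$, where $k\ge n$. A balanced family generates the group, since no non-trivial character equals $1$ on it. So there is $i\in J_{k+1}$ with $a_i\notin V_k$. Each element of $V_{k+1}$ has the form $v+ja_i$ with $v\in V_k$ and $0\le j<p$. Hence $\|\theta(\cdot)\|<\delta$ on $V_{k+1}$, and 2.3 improves this bound to $\delta/2$. By induction, the bound $\delta/2$ holds on all of $V$.

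Since $\max_{i\in J_k}\|\theta(a_i)\|\to0$, another application of 2.3 gives $\max_{v\in V_k}\|\theta(v)\|\to0$. The $V_k$ increase to $V$, so $\theta=1$. This proves the claim.

Now let $\mathcal L_n$ consist of the $\theta\in\mathcal L$ with $\|\theta(a_i)\|<\varepsilon/2$ for all $i\in J_k$, $k>n$. If $\theta,\theta'\in\mathcal L_n$ are distinct, the claim applied to $\theta\theta'^{-1}$ gives
$$\max_{v\in V_n}\|\theta(v)\theta'(v)^{-1}\|\ge\delta/2.$$
The space $\mathrm H^1(\sigma)^{V_n}$ is separable, so $\mathcal L_n$ is countable. Finally, $\mathcal L=\bigcup_n\mathcal L_n$. Q.E.D.

## 3. 1-cohomology for quotients of Bernoulli shifts

From now on $G$ is non-amenable. Let $\Lambda$ be a countable discrete abelian group and $K=\widehat\Lambda$. Realize $\beta$ on $(K\times\mathbb T)^G$. Let $K$ act by simultaneous translation of the $K$-coordinates, and write $(k\cdot u)(x)=u(kx)$. Popa's action $\sigma_\Lambda$ is the restriction of $\beta$ to the $K$-invariant functions. It has stable spectral gap, and it is free because it has the shift on $\mathbb T^G$ as a quotient. Since $\beta\times\beta\simeq\beta$, we have
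$$\sigma_{\Lambda\oplus\Lambda'}\simeq\sigma_\Lambda\times\sigma_{\Lambda'},\qquad\sigma_\Lambda\simeq\sigma_\Lambda\times\beta.\tag{3.0}$$

For $\lambda\in\Lambda$, let $u_\lambda$ be the character $\lambda$ evaluated on the $K$-coordinate at the identity of $G$. Then $k\cdot u_\lambda=\lambda(k)u_\lambda$, so $\partial u_\lambda$ is a cocycle for $\sigma_\Lambda$. The following lemma is essentially ([P06], 2.9).

**3.1. Lemma.** *The map $\Delta(\chi,\lambda)=[\chi\,\partial u_\lambda]$ is a topological group embedding of $\mathrm{Char}(G)\times\Lambda$ into $\mathrm H^1(\sigma_\Lambda)$. Its image is the kernel of the natural map $\mathrm H^1(\sigma_\Lambda)\to\mathrm H^1(\beta)/\mathrm{Char}(G)$.*

*Proof.* Clearly $\Delta$ is a continuous morphism into this kernel. Conversely, suppose that $w=\chi\,\partial u$ takes $K$-invariant values. Then $(k\cdot u)u^*$ is $G$-invariant for each $k$, hence constant. So $k\cdot u=\lambda(k)u$ for a continuous character $\lambda$ of $K$. The unitary $uu_\lambda^*$ is $K$-invariant, and therefore $[w]=\Delta(\chi,\lambda)$.

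Suppose now that $\Delta(\chi_n,\lambda_n)\to1$. There are unitaries $u_n$ with $k\cdot u_n=\lambda_n(k)u_n$ and $\chi_n\partial u_n\to1$. Since $\|(\chi_n\otimes\kappa_\beta)(m)\|\le r(\kappa_\beta)<1$, formula (1.3.1) gives $\|u_n-\tau(u_n)\|_2\to0$. For large $n$ we thus have $\tau(u_n)\ne0$, which forces $\lambda_n$ to be trivial. Also $\partial u_n\to1$, so $\chi_n\to1$. This proves both injectivity and continuity of the inverse. Q.E.D.

*3.2. Proof of Theorems 3 and 1 in the torsion free case.* Suppose $\mathrm H^1(\beta)/\mathrm{Char}(G)$ is torsion free. By 3.1, every torsion element of $\mathrm H^1(\sigma_\Lambda)$ lies in the image of $\Delta$. This proves part $1^\circ$ of Theorem 3.

Let $p_1,p_2,\dots$ be the primes, and set
$$\Lambda_S=\bigoplus_{n\in S}(\mathbb Z/p_n)^{(\mathbb N)},\qquad\sigma^S=\sigma_{\Lambda_S}.$$
If $S\subset S'$, the required embedding comes from (3.0) and 1.4.$2^\circ$.

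If $n\in S\setminus S'$, then $\mathrm H^1(\sigma^S)$ contains an infinite discrete subgroup of exponent $p_n$. On the other hand, $\{c\in\mathrm H^1(\sigma^{S'}):c^{p_n}=1\}$ is isomorphic to $\{\chi\in\mathrm{Char}(G):\chi^{p_n}=1\}$, which is compact. Discrete subgroups of compact groups are finite, so there is no embedding. Q.E.D.

## 4. 1-cohomology for extensions of Bernoulli shifts

In this section we assume that $\mathrm H^1(\beta)/\mathrm{Char}(G)$ has an element of prime order $p$, represented by a cocycle $w$. As $\mathrm B^1(\beta)$ is divisible, we can arrange that $w^p$ is a character. For $1\le j<p$, the cocycle $w^j$ is not cohomologous to a character.

*4.1. Resampling.* Let $\nu$ be the Haar measure on $\mathbb T$, and $\nu_{\rm diag}$ its image on the diagonal of $\mathbb T^2$. For $0<t\le1$ put
$$\nu_t=2^{-t}\nu_{\rm diag}+(1-2^{-t})\,\nu\times\nu.$$
Let $\beta_t\simeq\beta$ be the Bernoulli shift on $Y_t=(\mathbb T^2,\nu_t)^G$. We write its points as pairs $(x,y)$ with $x,y\in\mathbb T^G$. Then
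$$W_{t,g}(x,y)=w_g(x)\overline{w_g(y)}$$
defines a cocycle $W_t$ for $\beta_t$, and $W_t^p=1$.

Decompose $L^2(\mathbb T^G)=\bigoplus_F\mathcal H_F$, where $F$ runs over the finite subsets of $G$ and $\mathcal H_F=\bigotimes_{g\in F}(L^2(\mathbb T)\ominus\mathbb C)$. Let $P_t$ act on $\mathcal H_F$ as the scalar $2^{-t|F|}$. Checking on elementary tensors, one finds
$$\int_{Y_t}f(x)\overline{f'(y)}=\langle P_tf,f'\rangle.$$
For $1\le j<p$ we put
$$\varphi_{j,t}(g)=\tau(W_{t,g}^j)=\langle P_tw_g^j,w_g^j\rangle\in(0,1].$$

**4.2. Lemma.** *$1^\circ$. We have $\varphi_{j,t}\le(\varphi_{j,1})^t$, and $|W_t|\to0$ as $t\to0$.*

*$2^\circ$. If $\xi,\xi'\in L^\infty(Y_t)$ depend on finitely many coordinates, then there is a constant $C$ such that $|\langle\pi_{W_t^j}(g)\xi,\xi'\rangle|\le C\varphi_{j,t}(g)$ for all $g$.*

*$3^\circ$. There is $r_0$ with $\|\lambda_G(m)\|\le r_0<1$ such that $\sum_gm^{*n}(g)\varphi_{j,1}(g)\le r_0^n$ for all $n$ and all $1\le j<p$.*

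*Proof.* $1^\circ$. Since $P_t=(P_1)^t$, the inequality is Jensen's inequality for the concave function $s\mapsto s^t$. As $t\to0$, $P_t\to1$ strongly. So $|W_t|^2=\sum_gm(g)(2-2\varphi_{1,t}(g))\to0$ by dominated convergence.

$2^\circ$. The coefficient equals $\int_{Y_t}\Phi(x,y)f(x)\overline{f(y)}$, where $f=w_g^j$ and $\Phi=\beta_{t,g}(\xi)\overline{\xi'}$. The function $\Phi$ depends only on the coordinates in a finite set $F\subset G$. Both $|F|$ and $\|\Phi\|_\infty$ are bounded independently of $g$.

By the Cauchy–Schwarz inequality, the form
$$(f_1,f_2)\mapsto\int\Phi(x,y)f_1(x)\overline{f_2(y)}\,d\nu_t^F$$
on $L^2(\mathbb T^F)$ is given by an operator $T$ with $\|T\|\le\|\Phi\|_\infty$. Write $P_t=P'\otimes P''$ on $L^2(\mathbb T^F)\otimes L^2(\mathbb T^{G\setminus F})$. The coefficient is then $\langle(T\otimes P'')f,f\rangle$. Since $P''\ge0$ and $P'\ge2^{-t|F|}$, its modulus is at most
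$$\|\Phi\|_\infty\langle(1\otimes P'')f,f\rangle\le2^{t|F|}\|\Phi\|_\infty\langle P_tf,f\rangle.$$

$3^\circ$. The sum equals $\langle\pi_{W_1^j}(m)^n1,1\rangle$. By 1.4.$1^\circ$ it is enough to show that $W_1^j$ is not a coboundary.

Let $x,x'\in\mathbb T^G$ and $\omega\in\{0,1\}^G$ be independent and uniformly distributed. Put $y_g=x_g$ if $\omega_g=0$, and $y_g=x'_g$ otherwise. Each of the pairs $(x,y)$ and $(y,x')$ defines an equivariant m.p. map to $Y_1$. If $W_1^j$ were a coboundary, then so would be the product of its two pull-backs, which is $w_g^j(x)\overline{w_g^j(x')}$. By 1.4.$2^\circ$ this product would already be a coboundary for $\beta\times\beta$. By 1.4.$3^\circ$, $w^j$ would then be cohomologous to a character, a contradiction. Q.E.D.

Let $J$ be a countable set and let $t_i\in(0,1]$, $i\in J$. The product action on $Y=\prod_{i\in J}Y_{t_i}$ is again isomorphic to $\beta$, and we denote it by $\beta$ as well. For a finitely supported $\alpha\in(\mathbb Z/p)^{(J)}$ put
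$$W^\alpha=\bigotimes_iW_{t_i}^{\alpha_i},\qquad\operatorname{wt}(\alpha)=\sum_{i:\,\alpha_i\ne0}t_i.$$
The map $\alpha\mapsto W^\alpha$ is a morphism into the group of cocycles on $Y$.

**4.3. Lemma.** *If $\alpha\ne0$ and $s=\min\{1,\operatorname{wt}(\alpha)/p\}$, then $r(\pi_{W^\alpha})\le r_0^s$.*

*Proof.* Choose $1\le j<p$ with $\sum_{i:\,\alpha_i=j}t_i\ge s$. Let $\pi'$ be any unitary representation and put $\pi=\pi_{W^\alpha}\otimes\pi'$.

Consider the vectors $(\bigotimes_i\xi_i)\otimes\xi'$, where each $\xi_i$ is bounded and depends on finitely many coordinates, and $\xi_i=1$ for all but finitely many $i$. Their linear span is dense. For $\xi$ in this span, parts $1^\circ$ and $2^\circ$ of 4.2 give
$$|\langle\pi(g)\xi,\xi\rangle|\le C_\xi\prod_{i:\,\alpha_i=j}\varphi_{j,t_i}(g)\le C_\xi\,\varphi_{j,1}(g)^s.$$
By concavity and 4.2.$3^\circ$, it follows that
$$\langle\pi(m)^{2n}\xi,\xi\rangle\le C_\xi\Big(\sum_gm^{*2n}(g)\varphi_{j,1}(g)\Big)^s\le C_\xi\,r_0^{2ns}.$$
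So the spectral measure of the self-adjoint operator $\pi(m)$ at $\xi$ is supported in $[-r_0^s,r_0^s]$. By density, $\|\pi(m)\|\le r_0^s$. Q.E.D.

We now choose balanced families which satisfy no relation of small weight. Let $V$ and $V_k$ be as in Theorem 4. For $I\subset\mathbb N$, let $N_I\subset V$ be the span of $\{e_{2l}:l\in I\}$.

**4.4. Lemma.** *There exist $k_0$, a set $J=\bigsqcup_{k\ge k_0}J_k$ and balanced families $(a_i)_{i\in J_k}$ in $V_k$ with the following property. If we set $t_i=k^{-1/2}$ for $i\in J_k$, then every non-zero $\alpha\in(\mathbb Z/p)^{(J)}$ with $\sum_i\alpha_ia_i\in N_{\mathbb N}$ satisfies $\operatorname{wt}(\alpha)\ge p$.*

*Proof.* Take $|J_k|=k^2$. Choose all the $a_i$ independently, with $a_i$ uniform in $V_k$ for $i\in J_k$.

For a non-trivial character $\gamma$ of $V_k$, the variables $\operatorname{Re}\gamma(a_i)$, $i\in J_k$, have mean $0$ and lie in $[-1,1]$. By Hoeffding's inequality, their average exceeds $1/2$ with probability at most $\exp(-k^2/8)$. There are fewer than $p^k$ such characters.

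Next, let $\alpha\ne0$ have weight less than $p$, and let $k$ be the largest index for which $\alpha$ is non-zero on $J_k$. Then $\alpha$ has fewer than $p\sqrt k$ non-zero entries, among at most $k^3$ positions. So for a given $k$ there are at most $(pk^3)^{p\sqrt k}$ such $\alpha$. For each of them, $\sum_i\alpha_ia_i$ is uniform in $V_k$. It therefore belongs to $N_{\mathbb N}$ with probability at most $p^{-k/2}$.

The probability that some requirement fails is thus at most
$$\sum_{k\ge k_0}\Big(p^k\exp(-k^2/8)+(pk^3)^{p\sqrt k}p^{-k/2}\Big).$$
The series converges, so this is less than $1$ for large $k_0$. Q.E.D.

*4.5. The actions $\rho_I$.* Fix $J$, $a_i$ and $t_i$ as in 4.4, together with the corresponding $Y$ and $W^\alpha$. The map $q(\alpha)=\sum_i\alpha_ia_i$ is onto $V$, because balanced families generate. Put $D_I=q^{-1}(N_I)$. For $\alpha\in D_I$, let $z_\alpha$ denote $\alpha$ viewed as a function on the compact group $\widehat{D_I}$. We let $G$ act on $A_I=L^\infty(Y\times\widehat{D_I})$ by
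$$\rho_{I,g}(f\otimes z_\alpha)=W^\alpha_g\,\beta_g(f)\otimes z_\alpha.$$
This is the skew product over $\beta$ defined by the $\widehat{D_I}$-valued cocycle $(W^\alpha)_{\alpha\in D_I}$. It is free, since $\beta$ is.

For an abelian topological group $P$, let $\mathcal K(P)$ be the collection of all sets
$$\{l\in\mathbb N:\theta(e_{2l})=1\},$$
where $\theta:V\to P$ runs over the morphisms with $\theta(a_i)\to1$. Two properties of this invariant will be used. The first is immediate, and the second follows from Theorem 4.

**(4.5.1)** If there is a continuous injective morphism $P\to P'$, then $\mathcal K(P)\subset\mathcal K(P')$.

**(4.5.2)** If $\sigma'$ is a strongly ergodic action of a countable group, then $\mathcal K(\mathrm H^1(\sigma'))$ is countable.

**4.6. Proposition.** *For every $I\subset\mathbb N$ we have $r(\kappa_{\rho_I})\le r_0$ and $I\in\mathcal K(\mathrm H^1(\rho_I))$.*

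*Proof.* Fourier expansion on $\widehat{D_I}$ gives
$$\kappa_{\rho_I}=\kappa_\beta\oplus\bigoplus_{0\ne\alpha\in D_I}\pi_{W^\alpha}.$$
Every $\alpha$ occurring here has weight at least $p$, by 4.4. So the first assertion follows from 4.3.

For $\alpha\in D_I$ we have $W^\alpha\otimes1=\partial(1\otimes z_\alpha)$. Since $\ker q\subset D_I$, the formula
$$\theta(q(\alpha))=[W^\alpha\otimes1],\qquad\alpha\in(\mathbb Z/p)^{(J)},$$
defines a morphism $\theta:V\to\mathrm H^1(\rho_I)$. It is trivial on $N_I$. By 4.2.$1^\circ$, we have $\|\theta(a_i)\|\le|W_{t_i}|\to0$.

Let $l\notin I$, and choose $\alpha$ with $q(\alpha)=e_{2l}$. The coset $\alpha+D_I$ is contained in $D_{\mathbb N}\setminus\{0\}$. By 4.3 and 4.4, the representation
$$\pi_{W^\alpha\otimes1}=\bigoplus_{\alpha'\in\alpha+D_I}\pi_{W^{\alpha'}}$$
has no non-zero invariant vector. So $W^\alpha\otimes1$ is not a coboundary. Thus $\theta(e_{2l})=1$ exactly when $l\in I$. Q.E.D.

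*4.7. Proof of part $2^\circ$ of Theorem 3.* The assertions about the $\rho_I$ follow from 4.6, (4.5.1) and (4.5.2).

For the remaining assertion, apply 4.3 with an infinite index set and all weights equal to $t$. This gives infinitely many classes in $\mathrm H^1(\beta)$, one for each copy of $W_t$. They satisfy $c^p=1$ and $\|c\|\le|W_t|$. By (1.3.1), their mutual distances are at least $(2-2r_0^{2t/p})^{1/2}>0$. Since $|W_t|\to0$ as $t\to0$, the group $\{c\in\mathrm H^1(\beta):c^p=1\}$ is not locally compact.

By (3.0) and 1.4.$2^\circ$, the same holds with $\sigma_\Lambda$ in place of $\beta$. But the corresponding subgroup of $\mathrm{Char}(G)\times\Lambda$ is locally compact. So the torsion subgroups are not topologically isomorphic. Q.E.D.

This already gives continuum many isomorphism classes of $\mathrm H^1$-groups. To obtain the precise statement of Theorem 1, we choose a sequence of sets $I$ at random. For $\mathbf I=(I_n)_{n\ge0}$, let $\rho_{\mathbf I}=\prod_n\rho_{I_n}$. This action has stable spectral gap, because the bound in 4.6 is independent of $I$.

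**4.8. Lemma.** *There is a sequence $(I_n)_{n\ge0}$ of subsets of $\mathbb N$ such that, for every $n$,*
$$I_n\notin\mathcal K\Big(\mathrm H^1\Big(\prod_{n'\ne n}\rho_{I_{n'}}\Big)\Big).$$

*Proof.* Give $2^{\mathbb N}$ the fair coin tossing measure, and give the space $\Omega$ of sequences $\mathbf I$ the product measure. We first check that
$$R=\{(I,\mathbf I)\in2^{\mathbb N}\times\Omega: I\in\mathcal K(\mathrm H^1(\rho_{\mathbf I}))\}$$
is an analytic set.

Let $\rho$ be the product of the actions $\rho_{\mathbb N}$ on $B=\overline\bigotimes_{n\ge0}A_{\mathbb N}$. Then $\rho_{\mathbf I}$ is the restriction of $\rho$ to $B_{\mathbf I}=\overline\bigotimes_nA_{I_n}$. The Fourier summands of $L^2(B)$ are indexed by the finitely supported sequences $(\alpha_n)$ in $D_{\mathbb N}$. The space $L^2(B_{\mathbf I})$ is the sum of those with $q(\alpha_n)\in N_{I_n}$ for all $n$. For each summand, this is a clopen condition on $\mathbf I$. So the projection onto $L^2(B_{\mathbf I})$ is strongly continuous in $\mathbf I$, and the set
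$$\{(\mathbf I,u)\in\Omega\times\mathcal U(B):u\in B_{\mathbf I}\}$$
is closed.

By ergodicity, $\partial$ is injective on $\mathcal U(B)/\mathbb T$. Hence the set of pairs $(\mathbf I,\partial u)$ with $u\in\mathcal U(B_{\mathbf I})$ is an injective continuous image of a Polish space. It is therefore Borel ([K95], 15.1).

Now $(I,\mathbf I)\in R$ if and only if there exist a morphism $v\mapsto C^v$ from $V$ to $\mathrm Z^1(\rho)$ and unitaries $(u_i)_{i\in J}$ in $B$ such that:

- all $C^v_g$ and all $u_i$ belong to $B_{\mathbf I}$;
- $|C^{a_i}\partial u_i|\to0$;
- for every $l$, one has $l\in I$ if and only if $C^{e_{2l}}\in\partial\,\mathcal U(B_{\mathbf I})$.

These conditions are Borel. So $R$ is analytic, and hence measurable ([K95], 21.10).

By (4.5.2), the section of $R$ over each $\mathbf I$ is countable. By Fubini's theorem, $R$ is null. For each $n$, the map $\mathbf I\mapsto(I_n,(I_{n'})_{n'\ne n})$ from $\Omega$ to $2^{\mathbb N}\times\Omega$ is measure preserving. Thus almost every sequence has the required property. Q.E.D.

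*4.9. End of the proof of Theorem 1.* In view of 3.2, only the case of this section remains. Take $(I_n)$ as in 4.8, and for $S\subset\mathbb N$ put
$$\sigma^S=\rho_{I_0}\times\prod_{n\in S}\rho_{I_n}.$$
These actions are free and have stable spectral gap. If $S\subset S'$, then 1.4.$2^\circ$ embeds $\mathrm H^1(\sigma^S)$ as a closed subgroup of $\mathrm H^1(\sigma^{S'})$.

The same lemma shows that $\mathrm H^1(\rho_{I_n})$ embeds into $\mathrm H^1(\sigma^S)$ when $n\in S$. It also shows that $\mathrm H^1(\sigma^S)$ embeds into $\mathrm H^1(\prod_{n'\ne n}\rho_{I_{n'}})$ when $n\in\mathbb N\setminus S$. Combining (4.5.1), 4.6 and 4.8, we recover $S$ from the topological group $\mathrm H^1(\sigma^S)$:
$$S=\{n\in\mathbb N: I_n\in\mathcal K(\mathrm H^1(\sigma^S))\}.$$
By (4.5.1), any continuous injective morphism $\mathrm H^1(\sigma^S)\to\mathrm H^1(\sigma^{S'})$ therefore forces $S\subset S'$. Q.E.D.

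**4.10. Remarks.** $1^\circ$. Both cases of Theorem 3 occur. The groups in $w\mathcal T$ belong to the first, by [P06]. The free groups $\mathbb F_n$, $2\le n\le\infty$, belong to the second. To see this, take the cocycle which equals a non-constant $\pm1$-valued function on one free generator and $1$ on the others. If it had the form $\chi\,\partial u$, then $u$ would be an eigenfunction for one of the other generators. By mixing $u$ would be constant, so the cocycle would be scalar valued, which is false. The proof of Theorem 1 never requires deciding which case holds for a given group.

$2^\circ$. Unlike (0.1), our results do not describe the whole group $\mathrm H^1(\sigma^S)$. They recover $S$ from its torsion subgroup, with the induced topology. Also, the actions of Section 3 are mixing, whereas those of Section 4 are only shown to be weakly mixing.

## References

[BLR93] M. Blum, M. Luby, R. Rubinfeld: *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. **47** (1993), 549–595.

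[BT18] L. Bowen, R. Tucker-Drob: *Superrigidity, measure equivalence, and weak Pinsker entropy*, arXiv:1805.03552.

[C80] A. Connes: *A factor of type II$_1$ with countable fundamental group*, J. Operator Theory **4** (1980), 151–153.

[DOT19] M. De Chiffre, N. Ozawa, A. Thom: *Operator algebraic approach to inverse and stability theorems for amenable groups*, Mathematika **65** (2019), 98–118.

[E07] I. Epstein: *Orbit inequivalent actions of non-amenable groups*, arXiv:0707.4215.

[GL09] D. Gaboriau, R. Lyons: *A measurable-group-theoretic solution to von Neumann's problem*, Invent. Math. **177** (2009), 533–540.

[GP05] D. Gaboriau, S. Popa: *An uncountable family of nonorbit equivalent actions of $\mathbb F_n$*, J. Amer. Math. Soc. **18** (2005), 547–559.

[GaLu17] E. Gardella, M. Lupini: *The complexity of conjugacy, orbit equivalence, and von Neumann equivalence of actions of nonamenable groups*, arXiv:1708.01327.

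[H05] G. Hjorth: *A converse to Dye's theorem*, Trans. Amer. Math. Soc. **357** (2005), 3083–3103.

[I11] A. Ioana: *Orbit inequivalent actions for groups containing a copy of $\mathbb F_2$*, Invent. Math. **185** (2011), 55–73.

[I16] A. Ioana: *Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap*, J. Eur. Math. Soc. **18** (2016), 2733–2784.

[K95] A. Kechris: "Classical Descriptive Set Theory", Springer, 1995.

[KN06] S. Khot, A. Naor: *Nonembeddability theorems via Fourier analysis*, Math. Ann. **334** (2006), 821–852.

[NN93] J. Naor, M. Naor: *Small-bias probability spaces: efficient constructions and applications*, SIAM J. Comput. **22** (1993), 838–856.

[OW80] D. Ornstein, B. Weiss: *Ergodic theory of amenable group actions I. The Rohlin lemma*, Bull. Amer. Math. Soc. **2** (1980), 161–164.

[O04] N. Ozawa: *There is no separable universal II$_1$-factor*, Proc. Amer. Math. Soc. **132** (2004), 487–490.

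[PS12] J. Peterson, T. Sinclair: *On cocycle superrigidity for Gaussian actions*, Ergodic Theory Dynam. Systems **32** (2012), 249–272.

[P06] S. Popa: *Some computations of 1-cohomology groups and construction of non orbit equivalent actions*, J. Inst. Math. Jussieu **5** (2006), 309–332. The numbering quoted here is that of arXiv:math/0407199.

[P08] S. Popa: *On the superrigidity of malleable actions with spectral gap*, J. Amer. Math. Soc. **21** (2008), 981–1000.

[T07] A. Törnquist: *Localized cohomology and some applications of Popa's cocycle super-rigidity theorem*, arXiv:0711.0158.
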